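\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fJ}{\mathfrak{J}}
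\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\begin{abstract}
We prove Vinogradov's mean value theorem for unipotent groups of arbitrary nilpotency class. For the universal curve in a free nilpotent group, the number of variables needed is optimal up to a factor $4+o(1)$.

We deduce the Hardy--Littlewood asymptotic formula in Waring's problem for every generating morphism $f\colon\A^r\to G$ to a unipotent group over a number field. For fixed $r$, the number of factors is polynomial in $\dim G$ and $\deg f$. As a consequence, we determine which elements are bounded products of values of $f$ at integers of the natural size, up to the boundary of a real cone. No inverses are used, and the field may have real places.
\end{abstract}

\title[Vinogradov's theorem for unipotent groups]{Vinogradov's mean value theorem and Waring's problem for unipotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

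\maketitle

\section{Introduction}

Hilbert proved that every positive integer is a sum of boundedly many $k$th powers of non-negative integers, and Kamke \cite{Ka} extended this to polynomials. Much of the quantitative theory rests on Vinogradov's mean value theorem, which bounds the number of solutions of
$$x_1^j+\cdots+x_s^j=y_1^j+\cdots+y_s^j,\qquad 1\le j\le k.$$
The classical method, given a $p$-adic form by Linnik \cite{Li}, needs $s$ of order $k^2\log k$. Wooley \cite{W1} reached the correct order $k^2$ by efficient congruencing, and the sharp range was found in \cite{BDG,W2}. Parsell, Prendiville and Wooley \cite{PPW} showed that $s\ge m(w+1)$ suffices for every translation-dilation invariant system of $m$ independent forms of degree at most $w$.

Larsen and Nguyen \cite{LN} posed Waring's problem for a morphism $f\colon \A^1\to G$ to a unipotent group. They proved that over a totally imaginary number ring, bounded products of values of a generating morphism fill a subgroup of finite index. They asked which elements are bounded products over a general number ring, where positivity intervenes. Hu \cite{Hu} showed that in Heisenberg groups over $\Z$ one obtains the points of a finite index subgroup in a suitable cone, and recorded Larsen's question whether this holds in all nilpotent groups. For alternating products in certain universal groups of class $2$, an asymptotic formula was proved by Ionescu, Magyar, Mirek and Szarek \cite[Theorem 4.1]{IMMS2}. Circle methods in arbitrary class have very recently been developed for pointwise ergodic theory; see Song \cite{So} and the announcement \cite{I}. We know of no earlier mean value theorem in arbitrary class whose number of variables has the right order of magnitude.

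This paper proves such a theorem. Let $f\colon \A^r\to H$ be a translation-dilation invariant morphism to a graded unipotent group of dimension $m$, largest weight $w$ and total weight $D$. We show that
$$f(x_1)^{-1}f(x_2)\cdots f(x_{2s-1})^{-1}f(x_{2s})=1$$
has asymptotically $CN^{2rs-D}$ integer solutions in $[0,N)^{2rs}$ as soon as
$$s\ge 4mw+2.$$
The diagonal solutions show that $s\ge D/r$ is necessary. For the universal curve in a free nilpotent group, $r=1$ and $mw=(1+o(1))D$ as the class grows.

In \S2 we lift an arbitrary generating morphism to an invariant one and bound the singular locus of the product map. The mean value theorem (Theorem~\ref{mvt}) is proved in \S3. The use of congruences there comes from Linnik and Wooley. Their arguments reorder the variables by H\"older's inequality, which is not available to us. Instead we prove a stronger inequality, with coefficients in the group von Neumann algebra, and truncate these coefficients before multiplying them. In \S4 we deduce a Weyl inequality. In \S5 we obtain the asymptotic formula in Waring's problem over all number rings (Theorem~\ref{asymptotic}). For a curve of degree $d$ in a group $G$ of class $c$ over $K$, it holds with $8[K:\Q](cd)^3\dim G+4$ factors. In \S6 we apply it to the question of Larsen and Nguyen (Theorem~\ref{bounded}).

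We do not reach the critical exponent in the mean value theorem, and $mw$ can be much larger than $D$ for unbalanced gradings. Our description of bounded products leaves aside the directions on the boundary of the cone. It concerns products whose variables have the size dictated by the element represented, a restriction which is automatic for sequences indexed by $\N$.

\section{Generating morphisms}

All unipotent groups are non-trivial, of characteristic zero, and identified with their Lie algebras by the exponential map. Juxtaposition denotes the group law and $+$ denotes addition of vectors. Degrees of morphisms are taken in these coordinates. For $f\colon\A^r\to G$ we put $f_0(x):=f(0)^{-1}f(x)$. We write $\E$ for an average and $e(t):=e^{2\pi it}$. Implied constants may depend on the group, the morphism and all other fixed data.

\begin{defn}
A morphism $f\colon \A^r\to G$ is \emph{generating} if the image of $f_0$ lies in no proper closed subgroup of $G$.
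\end{defn}

For $r=1$ this agrees with the notion in \cite{LN}.

\begin{defn}
Let $H$ be a unipotent group over $\Q$ with graded Lie algebra $\fh=\fh_1\oplus\cdots\oplus\fh_w$, and let $\delta_a$ be the automorphism acting on $\fh_j$ by $a^j$. A generating morphism $f\colon\A^r\to H$ is a \emph{Vinogradov system} if $f_0(ax)=\delta_af_0(x)$ and there are automorphisms $\tau_\xi$ of $H$, polynomial in $\xi\in\A^r$, such that
$$f(\xi+x)=f(\xi)\,\tau_\xi f_0(x),\qquad (\tau_\xi-1)\fh_j\subseteq\bigoplus_{i>j}\fh_i.$$
We put $m:=\dim H$ and $D:=\sum_j j\dim\fh_j\le mw$.
\end{defn}

An automorphism is determined by its effect on the values of $f_0$. Therefore
\begin{equation}
\label{identities}
\tau_{\xi+\eta}=\tau_\xi\tau_\eta,\qquad \delta_a\tau_\xi=\tau_{a\xi}\delta_a,\qquad f(\xi+ax)=f(\xi)\,\tau_\xi\delta_af_0(x).
\end{equation}

The classical example is $f(x)=(x,\ldots,x^w)$. For a non-commutative one, take the free unipotent group of class $w$ on generators $g_1,g_2$, and let $H$ be the normal subgroup of codimension $1$ generated by the values of $f(x)=g_1^xg_2^{-x}$. Here $\tau_\xi$ is conjugation by $g_2^\xi$. We call this the \emph{universal curve}. By Witt's formula, $m\sim 2^{w+1}/w$ and $D\sim2^{w+1}$.

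The following version of the usual lifting to a universal group reduces the general case to Vinogradov systems.

\begin{prop}
\label{cover}
Let $G$ be a unipotent group of class $c$ over a number field $K$, and let $f\colon\A^r\to G$ be generating, of degree at most $d$. Regard $G$ and $f$ as defined over $\Q$ by restriction of scalars. There are a Vinogradov system $\tilde f\colon \A^{r[K:\Q]}\to H$ and a surjective homomorphism $\pi\colon H\to G$ such that $\pi\circ\tilde f=f$ and
$$w\le cd,\qquad m\le [K:\Q]\binom{cd+r}{r+1}\dim_K G.$$
\end{prop}

\begin{proof}
Let $\fg$ be the Lie algebra of $G$, and grade $\fg[t_1,\ldots,t_r,u]$ by degree in $u$. For $x\in K^r$ put
$$\tilde f_0(x):=f(t)^{-1}f(t+ux)\in\fg[t,u],$$
and let $\fh$ be the Lie algebra over $\Q$ generated by these elements. As $\tilde f_0(ax)=\delta_a\tilde f_0(x)$ for $a\in\Q$, it is graded, in positive degrees. If $\fg^{(i)}$ denotes the lower central series, $\fh$ lies in the subalgebra $\sum_i\fg^{(i)}\otimes\Q[t,u]_{\le id}$. This gives the bounds on $w$ and $m$.

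The substitution $\tau_\xi\colon t\mapsto t+u\xi$ satisfies $\tilde f_0(\xi+x)=\tilde f_0(\xi)\tau_\xi\tilde f_0(x)$, so it preserves $\fh$, and $\tau_\xi-1$ raises the degree in $u$. Let $\pi$ be evaluation at $t=0$, $u=1$, so $\pi\circ\tilde f_0=f_0$. Since the $k$th powers span $K$ over $\Q$ for each $k\ge1$, the $\Q$-span of $f_0(K^r)$ is the $K$-span of the coefficients of $f_0$. Hence $\pi$ is surjective. Choose $h\in H(\Q)$ over $f(0)$ and put $\tilde f:=h\tilde f_0$.
\end{proof}

From now until the end of \S4, $f\colon\A^r\to H$ is a Vinogradov system. Choose a homogeneous basis $e_1,\ldots,e_m$ of $\fh$, of weights $w_1\le\cdots\le w_m$. The $k$th coordinates of $zz'-z-z'$ and of $\tau_\xi z-z$ involve only earlier coordinates of $z$ and $z'$. Dividing $e_1,e_2,\ldots$ in turn by suitable integers, we may therefore assume that $f$, $\tau$ and the group law have integer coefficients. Then $\Gamma:=\Z^m$ is a group containing $f(\Z^r)$ and preserved by $\tau_\xi$ for $\xi\in\Z^r$. Each $q\Gamma$ is a normal subgroup, whose cosets are the congruence classes modulo $q$.

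\begin{prop}
\label{singular}
Let $n:=4m$ and
$$\Phi(x_1,\ldots,x_n):=f(x_1)^{-1}f(x_2)\cdots f(x_{n-1})^{-1}f(x_n).$$
The locus $\Sigma\subset\A^{rn}$ where $d\Phi$ has rank less than $m$ has codimension at least $m/2$.
\end{prop}

\begin{proof}
We first note that an alternating product of $m$ factors, starting with either sign, is dominant. Let $Z_k$ be the closure of the image of the first $k$ factors; it is irreducible. If $\dim Z_{k+1}=\dim Z_k$, then $Z_kf(x)^{\pm1}=Z_{k+1}$ for all $x$. Thus $Z_k$ is invariant under right multiplication by all $f(x)^{\pm1}f(y)^{\mp1}$, and so $Z_k=H$.

A \emph{state} is a pair $(\lambda,\epsilon)$ with $\lambda\in\fh_\C^*\setminus\{0\}$ and $\epsilon=\pm1$. Each $x\in\C^r$ defines a \emph{step}
$$(\lambda,\epsilon)\longrightarrow(\lambda\circ\operatorname{Ad}f(x)^{\epsilon},-\epsilon),$$
which is undone by using the same $x$ again. The step is \emph{null} if $\lambda$ annihilates all the logarithmic derivatives $\partial_i(f^\epsilon)(x)f(x)^{-\epsilon}$. By the product rule, $(x_1,\ldots,x_n)\in\Sigma$ if and only if, for some $\lambda$, every step of the path $x_1,\ldots,x_n$ from $(\lambda,-1)$ is null.

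The \emph{depth} of a state is the least length of a path from it whose last step is not null. By dominance and generic smoothness, the depth lies between $1$ and $m$. Since steps are reversible, a step changes the depth by at most $1$. Suppose $(\lambda,\epsilon)$ has depth $k$. Nullity of the last step of a path of length $k$ is expressed by polynomial equations over $\Q(\lambda)$, not all trivial. Taking a coefficient with respect to the last $k-1$ steps, we get a non-zero polynomial $P\in\Q(\lambda)[x]$ such that every $x$ with $P(x)\ne0$ begins a path of length $k$ whose last step is not null. Thus a null step either lowers the depth by $1$ or satisfies $P(x)=0$.

Now take a point of $\Sigma(\C)$ and a corresponding $\lambda$, scaled to have a coordinate equal to $1$. At most $(n+m)/2$ steps of the path lower the depth. So for at least $(n-m)/2$ indices $i$, the point $x_i$ satisfies a non-trivial equation over $\Q(\lambda,x_1,\ldots,x_{i-1})$. The transcendence degree of $\Q(\lambda,x_1,\ldots,x_n)$ is therefore at most $m+rn-(n-m)/2=rn-m/2$. As $\Sigma$ is defined over $\Q$, this bounds its dimension.
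\end{proof}

\section{The unipotent mean value theorem}

Let $J_s(N)$ be the number of solutions of
$$f(x_1)^{-1}f(x_2)\cdots f(x_{2s-1})^{-1}f(x_{2s})=1,\qquad x_i\in\Z^r\cap[0,N)^r.$$
We put $s_0:=4mw+1$ and keep the notation $n=4m$.

\begin{thm}
\label{mvt}
For every Vinogradov system, every integer $s\ge s_0$ and every $\varepsilon>0$,
$$J_s(N)\ll N^{2rs-D+\varepsilon}.$$
\end{thm}

The $\varepsilon$ is removed for $s>s_0$ in Corollary~\ref{sharp}. Replacing $f$ by $f_0$ does not change $J_s$, so in this section we assume $f(0)=1$.

For a subgroup $\Gamma'\subseteq\Gamma$, let $\cL(\Gamma')$ be the von Neumann algebra generated by $\Gamma'$ acting on $\ell^2(\Gamma)$ on the left. The trace $\tr$ on $\cL(\Gamma)$ is the coefficient of the identity; it vanishes on $g\cL(\Gamma')$ if $g\notin\Gamma'$. We write $\|X\|$ for the operator norm and $|X|:=(X^*X)^{1/2}$. The norms $\|X\|_u:=(\tr|X|^u)^{1/u}$, $u\ge1$, satisfy the triangle and H\"older inequalities \cite{FK}. Let $d(X,\lambda)=d(X^*,\lambda)$ be the trace of the spectral projection of $|X|$ for $(\lambda,\infty)$. Then
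$$\|X\|_u^u=u\int_0^\infty\lambda^{u-1}d(X,\lambda)\,d\lambda,\qquad d(X,\lambda)\le\lambda^{-u}\|X\|_u^u.$$
The \emph{rank} of $X$ is $d(X,0)$.

Define $\Sigma$ over $\Z$ by the $m\times m$ minors of $d\Phi$. By Proposition~\ref{singular}, there is $C_0$ with $|\Sigma(\mathbb F_p)|\le C_0p^{rn-m/2}$ for all primes $p$. Since $s_0/4>D$, we can fix a prime $p$ such that
\begin{equation}
\label{prime}
(2C_0p^{-m/2})^{2s/n}\le\tfrac12p^{-D}\qquad\text{for all real }s\ge s_0.
\end{equation}

For $\zeta\in\Z^r\cap[0,p^c)^r$ put $\Gamma_{\zeta,c}:=\tau_\zeta\delta_{p^c}\Gamma$. This is both a subgroup and a lattice of index $p^{Dc}$, and
$$p^{wc}\Gamma\subseteq\Gamma_{\zeta,c}\subseteq p^c\Gamma.$$

\begin{defn}
A \emph{family of level $c$ and rank $\rho>0$} is a collection of operators $T_\zeta\in f(\zeta)\cL(\Gamma_{\zeta,c})$, for $\zeta\in\Z^r\cap[0,p^c)^r$, each of norm at most $1$ and rank at most $\rho$. For real $s\ge1$, let $M_s(c)$ be the supremum of $\|\E_\zeta T_\zeta\|_{2s}^{2s}/\rho$ over all $\rho$ and all such families. Let $\Delta(s)$ be the least non-negative number such that $M_s(c)\ll_\varepsilon p^{(\Delta(s)-D+\varepsilon)c}$ for every $\varepsilon>0$.
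\end{defn}

The triangle inequality gives $M_s(c)\le1$, so $\Delta(s)\le D$. As the average of a family is a contraction, $\Delta$ is non-increasing. Theorem~\ref{mvt} follows from one inequality for this function.

\begin{prop}
\label{recursion}
Let $s\ge s_0$ and let $\alpha>0$ be small. Define $s_1,s_2$ by
$$s_1=s-n\alpha=\alpha+(1-\alpha)s_2.$$
Then
$$w\Delta(s)\le(w-1)\Delta(s_1)+(1-\alpha)\Delta(s_2).$$
\end{prop}

\begin{proof}[Proof of Theorem~\ref{mvt}]
A monotone function is differentiable almost everywhere. Let $s>s_0$ be a point where $\Delta$ is differentiable. Since $s_2=s+(s-n-1)\alpha+O(\alpha^2)$, letting $\alpha\to0$ in Proposition~\ref{recursion} gives
$$\Delta(s)\le\bigl(s-n-1-(w-1)n\bigr)\Delta'(s)=(s-s_0)\Delta'(s)\le0.$$
By monotonicity, $\Delta(s)=0$ for all $s>s_0$.

We may assume $N=p^c$. The unitaries $f(\zeta)$ form a family of rank $1$, whose average $T$ satisfies $\|T\|_{2s}^{2s}=N^{-2rs}J_s(N)$. For any $\varepsilon>0$, splitting the spectrum of $|T|$ at $N^{-D}$ gives
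$$\|T\|_{2s}^{2s}\le N^{-D}+N^{D\varepsilon}\|T\|_{2s+\varepsilon}^{2s+\varepsilon}\ll N^{-D+(D+1)\varepsilon}.\qedhere$$
\end{proof}

It remains to prove Proposition~\ref{recursion}. Fix a family of level $c\ge1$ and rank $\rho$, with average $T$. For $b\le c$ and $\eta\in\Z^r\cap[0,p^b)^r$, let $T_{\eta,b}$ be the average of the $T_\zeta$ with $\zeta\equiv\eta\pmod{p^b}$. If $\zeta=\eta+p^b\zeta'$, then by \eqref{identities} the isomorphism $\tau_\eta\delta_{p^b}\colon\Gamma\to\Gamma_{\eta,b}$ carries $f(\zeta')$ to $f(\eta)^{-1}f(\zeta)$ and $\Gamma_{\zeta',c-b}$ to $\Gamma_{\zeta,c}$. It induces a trace preserving isomorphism of von Neumann algebras, under which the operators $f(\eta)^{-1}T_\zeta$ correspond to a family of level $c-b$. Hence, for all $s\ge1$,
\begin{equation}
\label{rescale}
T_{\eta,b}\in f(\eta)\cL(\Gamma_{\eta,b}),\qquad\|T_{\eta,b}\|_{2s}^{2s}\le M_s(c-b)\rho.
\end{equation}

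\begin{lem}
\label{congruence}
We can write $|T|^n=A+S$ so that the following hold.
\begin{itemize}
\item[(i)] For $s\ge s_0$, we have $\|2S\|_{2s/n}^{2s/n}\le\frac12p^{-D}M_s(c-1)\rho$.
\item[(ii)] If $wb\le c$ and $Q\in\cL(\Gamma_{\eta,b})$ is a projection, then $\tr(QA^*A)\ll p^{-Db}\tr Q$.
\end{itemize}
\end{lem}

\begin{proof}
As $n$ is even, $|T|^n$ is the average of the contractions
$$A_x:=T_{x_1}^*T_{x_2}\cdots T_{x_{n-1}}^*T_{x_n},\qquad x\in\Z^{rn}\cap[0,p^c)^{rn}.$$
Call $x$ singular if it reduces to a point of $\Sigma(\mathbb F_p)$. Let $S$ and $A$ be the contributions of the singular and the non-singular $x$. Then
$$S=p^{-rn}\sum_{\xi\in\Sigma(\mathbb F_p)}T_{\xi_1,1}^*T_{\xi_2,1}\cdots T_{\xi_{n-1},1}^*T_{\xi_n,1},$$
and (i) follows from H\"older's inequality, \eqref{rescale} and \eqref{prime}.

Since $p^c\Gamma$ is normal and contains every $\Gamma_{\zeta,c}$, we have $A_x\in\Phi(x)\cL(p^c\Gamma)$. Moreover $p^c\Gamma\subseteq\Gamma_{\eta,b}$. Thus $\tr(QA_x^*A_y)$ vanishes unless $\Phi(y)\in\Phi(x)\Gamma_{\eta,b}$, and its absolute value is always at most $\tr Q$. A coset of $\Gamma_{\eta,b}$ consists of $p^{cm-Db}$ classes modulo $p^c$. By B\'ezout's theorem, a fiber of $\Phi$ modulo $p$ has $O(p^{rn-m})$ non-singular points. By Hensel's lemma, a fiber modulo $p^c$ has $O(p^{c(rn-m)})$ of them. So for each $x$, only $O(p^{crn-Db})$ non-singular $y$ contribute. This proves (ii).
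\end{proof}

\begin{lem}
\label{projection}
For each $\lambda>0$ there is a projection $P\in\cL(\Gamma)$ such that
$$d(T,\lambda)\le d(2S,\lambda^n)+\tr P,\qquad P\le4\lambda^{-2n}A^*A,$$
and $\|Tv\|\ge\lambda\|v\|/3$ for all $v$ in the range of $P$.
\end{lem}

\begin{proof}
Let $P_1$ be the spectral projection of $|T|$ for $(\lambda,\infty)$, and let $P_2$ be its intersection with that of $|2S^*|$ for $[0,\lambda^n]$. Then $\tr P_2\ge d(T,\lambda)-d(2S,\lambda^n)$. For $u$ in the range of $P_2$, put $v:=A^*u=|T|^nu-S^*u$. The vector $|T|^nu$ lies in the range of $P_1$, and
$$\|S^*u\|\le\tfrac12\lambda^n\|u\|\le\tfrac12\bigl\||T|^nu\bigr\|.$$
It follows that $\|v\|\ge\frac12\lambda^n\|u\|$ and $\|P_1v\|\ge\|v\|/3$. The second inequality gives $\|Tv\|\ge\lambda\|v\|/3$. The first shows that $A^*P_2$ has closed range, and that the projection $P$ onto this range satisfies $\tr P=\tr P_2$ and
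$$\tfrac14\lambda^{2n}P\le(A^*P_2)(A^*P_2)^*\le A^*A.\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition~\ref{recursion}]
Put $b:=\lfloor c/w\rfloor$. Let $p^{-Dc}\le\lambda\le1$, and let $P$ be given by Lemma~\ref{projection}. Choose $\ell\ll c$ with $2^{-\ell}\le\lambda/6$. For $\mu=1,\frac12,\ldots,2^{1-\ell}$, let $Q^\mu_\eta$ be the spectral projection of $|T_{\eta,b}|$ for $(\mu/2,\mu]$, and put
$$T^\mu:=\E_\eta\, T_{\eta,b}Q^\mu_\eta.$$
By \eqref{rescale}, $Q_\eta^\mu\in\cL(\Gamma_{\eta,b})$ and
$$\tr Q^\mu_\eta\le\rho_\mu:=(\mu/2)^{-2s_1}M_{s_1}(c-b)\rho.$$

Since $\|T-\sum_\mu T^\mu\|\le\lambda/6$, we have $\sum_\mu\|T^\mu v\|\ge\lambda\|v\|/6$ on the range of $P$. Put $\lambda':=\lambda/(7\ell)$, and let $P_\mu\le P$ be the spectral projection of $|T^\mu P|$ for $(\lambda',\infty)$. No non-zero vector in the range of $P$ is annihilated by all $P_\mu$. Therefore $\tr P\le\sum_\mu\tr P_\mu$.

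On the range of $P_\mu$ we have $\|T^\mu v\|\ge\lambda'\|v\|$, and we use this in two ways. First, the operators $\mu^{-1}T_{\eta,b}Q_\eta^\mu$ form a family of level $b$ and rank $\rho_\mu$. Hence
\begin{equation}
\label{first}
\tr P_\mu\le(\lambda')^{-2s_2}\|T^\mu\|_{2s_2}^{2s_2}\le(\mu/\lambda')^{2s_2}M_{s_2}(b)\rho_\mu.
\end{equation}
Second, by the triangle inequality and Lemma~\ref{projection},
$$(\lambda')^2\tr P_\mu\le\|T^\mu P_\mu\|_2^2\le\mu^2\max_\eta\tr(Q^\mu_\eta P)\le4\mu^2\lambda^{-2n}\max_\eta\tr(Q_\eta^\mu A^*A).$$
So Lemma~\ref{congruence}(ii) gives
\begin{equation}
\label{second}
\tr P_\mu\ll(\mu/\lambda')^2\lambda^{-2n}p^{-Db}\rho_\mu.
\end{equation}
Take the geometric mean of \eqref{first} and \eqref{second} with weights $1-\alpha$ and $\alpha$. By the choice of $s_1$ and $s_2$, the powers of $\mu$ cancel. Summing over $\mu$, we get
$$\lambda^{2s}\tr P\ll c^{O(1)}p^{-\alpha Db}M_{s_2}(b)^{1-\alpha}M_{s_1}(c-b)\rho\ll_\varepsilon p^{(\Delta^*-D+\varepsilon)c}\rho,$$
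where $w\Delta^*:=(w-1)\Delta(s_1)+(1-\alpha)\Delta(s_2)$.

Now integrate $2s\lambda^{2s-1}d(T,\lambda)$ over $0<\lambda\le1$. The range $\lambda<p^{-Dc}$ contributes $O(p^{-Dc}\rho)$, because $d(T,\lambda)\le\lambda^{-2}\rho$. In the remaining range we apply Lemma~\ref{projection}. The term $d(2S,\lambda^n)$ contributes at most $\|2S\|_{2s/n}^{2s/n}$, which is bounded in Lemma~\ref{congruence}(i). Taking the supremum over families, we obtain
$$p^{Dc}M_s(c)\le\tfrac12p^{D(c-1)}M_s(c-1)+O_\varepsilon\bigl(p^{(\Delta^*+\varepsilon)c}\bigr).$$
As $\Delta^*\ge0$, induction on $c$ gives $\Delta(s)\le\Delta^*$.
\end{proof}

\section{A Weyl inequality}

We now show that an average of values of $f$ is small except on vectors with arithmetic structure. As in \cite{IMMS1}, we work outward from the center. At each stage we follow Vinogradov in combining the mean value theorem with a large sieve inequality.

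Fix a compact convex set $\cB\subset\R^r$ with non-empty interior. For a large real number $N$, put
$$F:=\E_{x\in\Z^r\cap N\cB}\,f(x)\in\C[\Gamma],\qquad B:=F^*F.$$
For $z\in H(\R)$, put $|z|:=\max_i|z_i|N^{-w_i}$. If $|g|,|z|,|z'|\ll1$ and $\xi=O(N)$, then
\begin{equation}
\label{sizes}
|zz'|\ll|z|+|z'|,\qquad |gzg^{-1}|+|\tau_\xi z|+|g^{-1}(g+z)|\ll|z|.
\end{equation}
Indeed, applying $\delta_N^{-1}$ reduces this to $N=1$, where it holds because polynomials are Lipschitz on bounded sets.

Let $\Lambda_k:=\Z e_k+\cdots+\Z e_m$ and $\Lambda_{m+1}:=0$. The subgroup $q\Lambda_k$ is normal, and its commutators with $\Gamma$ lie in $q\Lambda_{k+1}$. Let $\Gamma$ act unitarily on a Hilbert space. All estimates in this section are uniform in the representation.

\begin{defn}
For $R\ge2$, a vector $v$ is \emph{$(k,q,R)$-smooth} if $\|v\|\le1$ and $\|zv-v\|\le R|z|$ for all $z\in q\Lambda_k$.
\end{defn}

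Only the elements with $|z|\le1$ matter. By \eqref{sizes}, if $v$ is $(k,q,R)$-smooth, then any average of vectors $gv$ with $|g|\ll1$ is $(k,q,O(R))$-smooth.

\begin{prop}
\label{weyl}
For every $\gamma\in(0,1)$ there is $h>0$ with the following property. If $N$ is large, $\|\psi\|\le1$ and $\|F\psi\|\ge N^{-h}$, then there are $q\le N^\gamma$ and a $(1,q,N^\gamma)$-smooth vector $v$ with $|\langle\psi,v\rangle|\ge N^{-\gamma}$.
\end{prop}

Put $s:=s_0$ and $E:=500sw$. The inductive step is the following.

\begin{lem}
\label{step}
Let $X$ be a fixed positive power of $N$ with $X^E\le N$, and let $N$ be large. If $q\le X$ and $v$ is $(k+1,q,X)$-smooth, then $Bv$ is within $X^{-2}$ of a sum of at most $X^E$ vectors, each $(k,q',X^E)$-smooth for some $q'\le X^E$.
\end{lem}

\begin{proof}[Proof of Proposition~\ref{weyl}]
Put $X_k:=N^{\gamma/(E+2)^k}$ and define $h$ by $N^{2mh}=X_m$. We claim that for $k=m,\ldots,0$ there is a $(k+1,q,X_k)$-smooth vector $v$, with $q\le X_k$, such that $|\langle B^k\psi,v\rangle|\ge1/X_k$. For $k=m$, take $v=\psi$ and use Jensen's inequality. To pass from $k$ to $k-1$, write $\langle B^k\psi,v\rangle=\langle B^{k-1}\psi,Bv\rangle$ and apply Lemma~\ref{step} with $X=X_k$. The case $k=0$ is the proposition.
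\end{proof}

\begin{proof}[Proof of Lemma~\ref{step}]
Let $j:=w_k$ and $U:=qe_k\in\Gamma$, and put
$$P:=\lceil X^{20s}\rceil,\qquad\kappa:=P^{-3w},\qquad L:=\lfloor\kappa N^j/(qX)\rfloor,\qquad L':=\lfloor\kappa^3L\rfloor.$$
Then $L'\ge1$, and $|U^t|\le\kappa/X$ for $|t|\le L$. For $1\le b\le P^w$, let $\fM_b$ be the set of $\theta\in\R/\Z$ for which $b$ is the least positive integer with $\|b\theta\|_{\R/\Z}\le1/L'$. Let $\fm$ be the complement of their union. For a vector $y$, define
$$\omega_\theta(y):=\E_{a,\xi,t}\bigl\|(\tau_\xi\delta_aU^t)y-e(a^jt\theta)y\bigr\|,$$
the average being over $1\le a\le P$, $\xi\in\Z^r\cap N\cB$ and $0\le t<L'$. We first prove that
\begin{equation}
\label{pointwise}
\|By\|\le\|Fy\|\le X^{-3}\|y\|+P\omega_\theta(y)\qquad(\theta\in\fm).
\end{equation}

We may assume $\|y\|=1$ and $\|Fy\|\ge X^{-3}$, and it suffices to show $\omega_\theta(y)\ge1/P$. Let $N_1:=\lfloor N/P^2\rfloor$, let $F_1$ be the average of $f_0$ on $\Z^r\cap[0,N_1)^r$, and let $\beta:=(F_1^*F_1)^s$. This is a positive definite probability measure on $\Gamma$, so Theorem~\ref{mvt} gives $\max\beta=\beta(1)\le XN_1^{-D}$. Shifting $\Z^r\cap N\cB$ by $O(PN_1)$ changes a proportion $O(1/P)$ of it. By \eqref{identities}, it follows that $\E_\xi\|(\tau_\xi\delta_aF_1)y\|\ge X^{-3}/2$ for each $a\le P$. Writing $\varphi_a(g):=\E_\xi\langle(\tau_\xi\delta_ag)y,y\rangle$, we get from Jensen's inequality
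$$(2X^3)^{-2s}\le\E_a\sum_g\beta(g)\varphi_a(g).$$
Replacing $\varphi_a(g)$ by $\E_te(-a^jt\theta)\varphi_a(gU^t)$ changes the right side by at most $\omega_\theta(y)$. Since $|\varphi_a|\le1$,
$$(2X^3)^{-2s}\le\omega_\theta(y)+\sum_g\E_a\bigl|\E_te(-a^jt\theta)\beta(gU^{-t})\bigr|.$$
Only $O(N_1^D)$ elements $g$ contribute, as $qL'\le N_1^j$. Since $\theta\in\fm$, the points $a^j\theta$ are $1/L'$-separated in $\R/\Z$. For such points the large sieve inequality \cite{MV} states that
$$\sum_a\Bigl|\sum_{0\le t<L'}c_te(-a^jt\theta)\Bigr|^2\le2L'\sum_t|c_t|^2.$$
So each $g$ contributes $O(P^{-1/2}\max\beta)$, and the sum over $g$ is $O(X^{1-10s})$. This proves \eqref{pointwise}.

Next put $W_\theta:=L^{-1/2}\sum_{0\le t<L}e(-t\theta)U^t$. Then $\int_0^1W_\theta^*W_\theta\,d\theta=1$, so
$$Bv=\sum_bv_b+v',\qquad v_b:=\int_{\fM_b}W_\theta^*W_\theta Bv\,d\theta,$$
where $\|v_b\|\le1$ and $\|v'\|^2\le\int_\fm\|W_\theta Bv\|^2d\theta$.

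We estimate $v'$. If $|g|\ll1$ and $0\le t<L$, the commutator of $g$ and $U^t$ lies in $q\Lambda_{k+1}$ and has size $O(\kappa/X)$. By Parseval's identity and the smoothness of $v$,
$$\int_0^1\|W_\theta Bv-BW_\theta v\|^2d\theta\ll\kappa^2.$$
For $a,\xi,t$ as in the definition of $\omega_\theta$, we have $a^jt\le\kappa^2L$ and $\tau_\xi\delta_aU^t=U^{a^jt}z$, where $z\in q\Lambda_{k+1}$ and $|z|\ll\kappa/X$. Again by Parseval,
$$\int_0^1\|(z-1)W_\theta v\|^2d\theta\ll\kappa^2,\qquad\int_0^1\|(U^{a^jt}-e(a^jt\theta))W_\theta v\|^2d\theta\le2\kappa^2.$$
Hence $\int_0^1\omega_\theta(W_\theta v)^2d\theta\ll\kappa^2$. Applying \eqref{pointwise} to $y=W_\theta v$, we conclude that $\|v'\|\le X^{-3}+O(P\kappa)\le X^{-2}$.

Finally, $v_b=\sum_tc(t)U^tBv$, where
$$c(t)=\max(1-|t|/L,0)\int_{\fM_b}e(-t\theta)\,d\theta.$$
The set $\fM_b$ has measure at most $2/L'$, and $e(b\theta)=1+O(1/L')$ on it. Therefore
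$$\sum_t|c(t)|\ll\kappa^{-3},\qquad\sum_t|c(t-b)-c(t)|\ll\frac{b+L/L'}{L'}\ll\frac{\kappa^{-6}b}{L}.$$
Any $z\in qb\Lambda_k$ with $|z|\le1$ can be written $U^{bl}z'$, where $z'\in q\Lambda_{k+1}$, $|z'|\ll|z|$ and $|bl|/L\ll X|z|/\kappa$. The first estimate controls the action of $z'$ on $v_b$, and the second that of $U^{bl}$. Together they give $\|zv_b-v_b\|\ll\kappa^{-7}X|z|$. Thus $v_b$ is $(k,qb,X^E)$-smooth.
\end{proof}

\section{The asymptotic formula over number rings}

Let $K$ be a number field with ring of integers $\cO$, and let $f\colon\A^r\to G$ be a generating morphism to a unipotent group over $K$. We identify $\cO^r$ with $\Z^{r[K:\Q]}$ and regard the Lie algebra $\fg$ as a vector space over $\Q$. A lattice in $\fg$ determines Haar measures on $\fg_\R:=\fg\otimes\R$ and $\fg_{\rm fin}:=\fg\otimes\hat\Z$.

Let $\fg^j$ be the span of the iterated brackets, of length one or more, of values of homogeneous components of $f_0$ whose degrees add up to at least $j$. Then $\fg^1=\fg$ and $[\fg^i,\fg^j]\subseteq\fg^{i+j}$. Choose complements $\fg^j=V_j\oplus\fg^{j+1}$, let $\delta_a$ act on $V_j$ by $a^j$, and put $D_f:=\sum_jj\dim_\Q V_j$. Define
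$$g\circ g':=\lim_{N\to\infty}\delta_N^{-1}\bigl((\delta_Ng)(\delta_Ng')\bigr),\qquad f_\infty(y):=\lim_{N\to\infty}\delta_N^{-1}f(Ny).$$
The first limit is the group law of the associated graded Lie algebra. For the second, let $H,\tilde f,\pi$ be as in Proposition~\ref{cover}. Then $\fg^j=\sum_{i\ge j}\pi(\fh_i)$, so $\pi_N:=\delta_N^{-1}\pi\delta_N$ converges to a surjective graded homomorphism $\pi_\infty\colon H\to(\fg,\circ)$, and $f_\infty(y)=\pi_\infty(\tilde f_0(y))$. Both limits are uniform on bounded sets.

\begin{thm}
\label{asymptotic}
Let $m,w$ be as in Proposition~\ref{cover} and let $M\ge8mw+4$. Let $\cB\subset(K\otimes\R)^r$ be compact and convex, with non-empty interior.
\begin{itemize}
\item[(i)] The distribution of $f(x_1)\cdots f(x_M)$, for independent uniform $x_i\in\hat\cO^r$, has a continuous density $\fS$ on $\fg_{\rm fin}$.
\item[(ii)] The distribution of $f_\infty(y_1)\circ\cdots\circ f_\infty(y_M)$, for independent uniform $y_i\in\cB$, has a continuous density $\fJ$ on $\fg_\R$.
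\item[(iii)] As $N\to\infty$, uniformly in $g\in G(K)$, the number of solutions of $f(x_1)\cdots f(x_M)=g$ with $x_i\in\cO^r\cap N\cB$ is
$$|\cO^r\cap N\cB|^M\,N^{-D_f}\bigl(\fS(g)\fJ(\delta_N^{-1}g)+o(1)\bigr).$$
\end{itemize}
\end{thm}

We first treat a Vinogradov system $f\colon\A^r\to H$, with the notation of \S4. Fix a word
$$\Psi(x)=f(x_1)^{\pm1}\cdots f(x_{l-1})^{\pm1}f(x_l),\qquad l\ge s_0+1.$$
Let $\nu$ be its distribution on $\Gamma=\Z^m$ for independent uniform $x_i\in\Z^r\cap N\cB$, and let $\hat\nu(\theta):=\sum_z\nu(z)e(\theta\cdot z)$ be the ordinary Fourier transform. Let $\cA(Q)$ be the set of $(\alpha,\beta)\in(\Q/\Z)^m\times\R^m$ such that $\alpha$ has order at most $Q$ and $\max_i|\beta_i|\le Q$. Put $Q:=N^{1/(10m)}$. The map $(\alpha,\beta)\mapsto\alpha+\delta_N^{-1}\beta\in(\R/\Z)^m$ is injective on $\cA(2Q)$. Let $\fM$ be the image of $\cA(Q)$.

\begin{lem}
\label{minor}
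There is $h'>0$ such that $\int_{\theta\notin\fM}|\hat\nu(\theta)|^2d\theta\ll N^{-D-h'}$.
\end{lem}

\begin{proof}
Write $\nu=\nu'F$ in $\C[\Gamma]$. The equation defining $J_s$ is invariant under a common translation of the variables. So H\"older's inequality and Theorem~\ref{mvt} give
$$\|\nu\|_2^2\le\|\nu'\|_2^2\le\|F\|_{2s_0}^{2s_0}\ll N^{-D+\varepsilon}.$$
Put $Z:=Q^{1/9}$. Let $K_q$ be the operator on $\ell^2(\Z^m)$ which averages the additive translations by $y\in q\Gamma$ with $|y|\le Z^{-5}$. Put
$$\cK:=Z^{-1}\sum_{q\le Z}K_q^2,\qquad\psi:=(1-\cK)^{\lceil Z^5\rceil}\nu/\|\nu\|_2.$$
Since $0\le\cK\le1$, we have $\|\psi\|_2\le1$ and $\langle\cK\psi,\psi\rangle\le Z^{-5}$. Hence $\|K_q\psi\|_2\le Z^{-2}$ for $q\le Z$. Also, $\psi$ is supported where $|x|\ll1$.

Let $\Gamma$ act on $\ell^2(\Gamma)$ by $(gv)(x)=v(xg)$, and let $v$ be $(1,q,Z)$-smooth with $q\le Z$. For $|x|\ll1$ and $y$ as above, $x+y=xz$ with $z\in q\Gamma$ and $|z|\ll Z^{-5}$, by \eqref{sizes}. For fixed $x$, the map $y\mapsto z$ is injective, and the two boxes have comparable cardinalities. Thus
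$$\sum_{|x|\ll1}|K_qv(x)-v(x)|^2\ll\E_z\|zv-v\|_2^2\ll Z^{-8}.$$
It follows that $\langle\psi,v\rangle=\langle K_q\psi,v\rangle+O(Z^{-4})\ll Z^{-2}$. By Proposition~\ref{weyl}, $\|F\psi\|_2<N^{-h}$ for this action, with some fixed $h>0$. Consequently
$$\|\nu\|_2\langle\nu,\psi\rangle=\|\nu\|_2\langle\nu',F\psi\rangle\ll N^{-D-h+\varepsilon}.$$
The left side equals $\int|\hat\nu|^2(1-\hat\cK)^{\lceil Z^5\rceil}$, where $\hat\cK$ is the multiplier of $\cK$. If $\theta\notin\fM$ and $q\le Z$, then $\|q\theta_i\|_{\R/\Z}>Z^9N^{-w_i}$ for some $i$, and summing a geometric series gives $|\hat K_q(\theta)|\le Z^{-3}$. So $(1-\hat\cK)^{\lceil Z^5\rceil}\ge1/2$ off $\fM$, and the lemma follows.
\end{proof}

Let $\Psi_0$ be the word $\Psi$ with $f_0$ in place of $f$.

\begin{prop}
\label{model}
The distributions of $\Psi$ on $\hat\Z^{rl}$ and of $\Psi_0$ on $\cB^l$ have densities $\sigma\in L^2(\hat\Z^m)$ and $\iota\in L^2(\R^m)$. For every locally constant $\sigma'$ and every smooth compactly supported $\iota'$,
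$$\lim_{N\to\infty}N^{-D}\sum_{z\in\Gamma}\bigl|N^D\nu(z)-\sigma'(z)\iota'(\delta_N^{-1}z)\bigr|^2=\|\sigma\otimes\iota-\sigma'\otimes\iota'\|_2^2.$$
\end{prop}

\begin{proof}
Let $S(\alpha)$ and $I(\beta)$ be the Fourier transforms of the two distributions. We have $\delta_N^{-1}\Psi(Ny)=\Psi_0(y)+O(1/N)$ on $\cB^l$. Splitting the variables into residue classes modulo the order of $\alpha$ and comparing sums with integrals, we find
$$\hat\nu(\alpha+\delta_N^{-1}\beta)=S(\alpha)I(\beta)+O(Q^2/N)\qquad\text{on }\cA(2Q).$$
For the product of counting measure and Lebesgue measure, $\cA(2Q)$ has measure $O(Q^{2m+1})$. So the error has squared $L^2$ norm $O(Q^{2m+5}N^{-2})=O(1/N)$. Since $d\theta=N^{-D}d\beta$, Lemma~\ref{minor} now gives
$$\int_{\cA(2Q)\setminus\cA(Q)}|SI|^2\ll N^{-h'}+N^{-1}.$$
This holds for every large $Q$, with $N=Q^{10m}$. Summing over powers of $2$, we see that $SI$ is square integrable. As $S(0)=I(0)=1$ and $I$ is continuous, so are $S$ and $I$. This gives $\sigma$ and $\iota$.

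By Poisson summation, the Fourier transform of $N^{-D}\sigma'(z)\iota'(\delta_N^{-1}z)$ equals $\hat\sigma'(\alpha)\hat\iota'(\beta)$ on $\fM$ and $0$ off $\fM$, up to an error smaller than any power of $N$. The limit now follows from Lemma~\ref{minor} and Plancherel's theorem.
\end{proof}

Taking $\Psi$ alternating, $\cB=[0,1]^r$ and $\sigma'=0$, we obtain the following.

\begin{cor}
\label{sharp}
For every Vinogradov system and every integer $s\ge4mw+2$, there is $C>0$ such that $J_s(N)\sim CN^{2rs-D}$.
\end{cor}

\begin{proof}[Proof of Theorem~\ref{asymptotic}]
We use the following fact about Riemann sums. Let $a$ and $b$ range over bounded equicontinuous families on $\hat\Z^m$ and $\R^m$, with the $b$ supported in a fixed compact set. Then, uniformly,
\begin{equation}
\label{riemann}
N^{-D}\sum_{z\in\Z^m}a(z)b(\delta_N^{-1}z)=\int a\int b+o(1).
\end{equation}
This follows by approximating $a$ by periodic functions, and it applies to any graded lattice.

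We begin with the Vinogradov system $\tilde f$. Split $\tilde f(x_1)\cdots\tilde f(x_M)$ into two words of length at least $s_0+1$, with distributions $\nu_1,\nu_2$ and local densities $\sigma_i,\iota_i$. Additive Haar measure is also Haar measure for the group law. So the local distributions of the whole product have densities
$$\tilde\fS:=\sigma_1*\sigma_2,\qquad\tilde\fJ:=\iota_1*\iota_2,$$
the convolutions being taken in $H(\hat\Z)$ and $H(\R)$. They have compact support, and as convolutions of $L^2$ functions they are continuous.

Choose locally constant $\sigma_i'$ and smooth compactly supported $\iota_i'$ within $\eta$ of $\sigma_i,\iota_i$ in $L^2$. By Proposition~\ref{model} and the Cauchy--Schwarz inequality, for large $N$, replacing each $\nu_i(z)$ by $N^{-D}\sigma_i'(z)\iota_i'(\delta_N^{-1}z)$ changes $N^D\nu_1*\nu_2$ by $O(\eta)$ at every point. By \eqref{riemann}, the value of the resulting function at $z$ is
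$$(\sigma_1'*\sigma_2')(z)\,(\iota_1'*\iota_2')(\delta_N^{-1}z)+o(1).$$
Since $\eta$ is arbitrary, we have, uniformly in $z\in\Gamma$,
\begin{equation}
\label{upstairs}
N^D(\nu_1*\nu_2)(z)=\tilde\fS(z)\tilde\fJ(\delta_N^{-1}z)+o(1).
\end{equation}
The left side and the main term vanish unless $|z|\ll1$. Extend $\tilde\fS$ by zero to $\fh\otimes\hat\Z$.

The distributions in (i) and (ii) are the images of $\tilde\fS$ and $\tilde\fJ$ under the linear surjections $\pi$ and $\pi_\infty$. Their densities are obtained by integrating along the fibers, so they are continuous.

For (iii), we sum \eqref{upstairs} over $\pi^{-1}(g)$. We may assume that $\delta_N^{-1}g$ is bounded. Let $\fh'':=\ker\pi_\infty$, which has total weight $D-D_f$, and let $\fh'$ be a graded complement. The restrictions $\pi',\pi_N',\pi_\infty'$ to $\fh'$ are block triangular with the same diagonal blocks. Hence they are isomorphisms with the same determinant. The fiber over $g$ consists of the points
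$$z=y+(\pi')^{-1}(g-\pi y),\qquad y\in\fh'',$$
and with $\bar y:=\delta_N^{-1}y$ we have
$$\delta_N^{-1}z=\bar y+(\pi_N')^{-1}(\delta_N^{-1}g-\pi_N\bar y).$$
Only those $y$ contribute which lie in a fixed lattice and have $\bar y$ bounded. There are $O(N^{D-D_f})$ of them, so the errors in \eqref{upstairs} add up to $o(N^{D-D_f})$. Apply \eqref{riemann} in $\fh''$ to the main terms, and use $\pi_N\to\pi_\infty$. Their sum is $N^{D-D_f}$ times the product of the two fiber integrals, up to $o(N^{D-D_f})$. This product is $\fS(g)\fJ(\delta_N^{-1}g)$, because the real and finite Jacobian factors of $\det\pi'$ cancel by the product formula.
\end{proof}

\section{Bounded products}

We keep the notation of Theorem~\ref{asymptotic}. Let $\cP\subseteq(K\otimes\R)^r$ be a closed convex cone with non-empty interior, such as the whole space or the totally non-negative vectors, and fix a norm $\|x\|$ on $(K\otimes\R)^r$. Let $\Gamma(f)$ be the group generated by $f(\cO^r\cap\cP)$. Let $\cC$ be the semigroup generated by $f_\infty(\cP)$ in $(\fg_\R,\circ)$. It is invariant under the dilations $\delta_t$, $t>0$.

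For $g=\sum_jg_j\ne0$ with $g_j\in V_j$, define the \emph{size} $N(g):=\max_j\|g_j\|^{1/j}$ and the \emph{direction} $\bar g:=\delta_{N(g)}^{-1}g$. Let $W_k$ be the set of such $g$ which are products of at most $k$ values $f(x)$ with $x\in\cO^r\cap\cP$ and $\|x\|\le kN(g)$.

\begin{thm}
\label{bounded}
The interior of $\cC$ is dense in $\cC$, and the following hold.
\begin{itemize}
\item[(i)] For each compact subset $\Omega$ of the interior of $\cC$, there is $k$ such that $W_k$ contains all but finitely many $g\in\Gamma(f)$ with $\bar g\in\Omega$.
\item[(ii)] Conversely, $W_k\subseteq\Gamma(f)$, and every limit of directions of distinct elements of $W_k$ lies in $\cC$.
\item[(iii)] If $K=\Q$, $r=1$ and $\cP=[0,\infty)$, then for each $k$ there is $k'$ such that every non-trivial product of at most $k$ elements of $f(\N)$ lies in $W_{k'}$.
\end{itemize}
\end{thm}

\begin{proof}
Apply Theorem~\ref{asymptotic} with $\cB=\{x\in\cP\mid\|x\|\le1\}$. Choose $\omega_0$ with $\fJ(\omega_0)>0$. A neighborhood of $\omega_0$ lies in $\cC$. Multiplying any point of $\cC$ by small dilates of this neighborhood shows that the interior of $\cC$ is dense in $\cC$.

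Since $\Gamma(f)\subseteq\pi(\Gamma)$, it has only finitely many elements of bounded size, and its closure $\hat\Gamma$ in $\fg_{\rm fin}$ is a profinite group. As $\cO^r\cap\cP$ is dense in $\hat\cO^r$, the support of $\fS$ lies in $\hat\Gamma$. By continuity, $\fS$ is bounded below by a positive constant on a coset $\gamma U$ of an open normal subgroup $U\subseteq\hat\Gamma$. A subsemigroup of a finite group is a group. So there is a finite set $\Xi$ of products of elements of $f(\cO^r\cap\cP)$ which meets every coset of $U$.

Let $\omega\in\Omega$. For small $t>0$ the point $\omega\circ(\delta_t\omega_0)^{-1}$ lies in $\cC$, so
$$\omega=f_\infty(y_1)\circ\cdots\circ f_\infty(y_l)\circ\delta_t\omega_0,\qquad y_i\in\cP.$$
Suppose $g\in\Gamma(f)$ has direction close to $\omega$ and large size $N$. Choose $x_i\in\cO^r\cap\cP$ with $x_i=Ny_i+O(1)$. Then choose $\xi\in\Xi$ so that the element $g'$ defined by
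$$g=f(x_1)\cdots f(x_l)\,\xi\,g'$$
lies in $\gamma U$. The point $\delta_{tN}^{-1}g'$ is close to $\omega_0$, so $\fS(g')\fJ(\delta_{tN}^{-1}g')$ is bounded away from zero. By Theorem~\ref{asymptotic}, $g'$ is a product of $M$ values of $f$ on $\cO^r\cap tN\cB$. Finitely many such neighborhoods of points $\omega$ cover $\Omega$, which proves (i).

For (ii), write each $g$ in the sequence as $f(x_1)\cdots f(x_l)$. Pass to a subsequence along which $l$ is constant and each $x_i/N(g)$ converges to some $y_i\in\cP$. Since $N(g)\to\infty$, the directions converge to $f_\infty(y_1)\circ\cdots\circ f_\infty(y_l)$.

For (iii), let $\chi\colon G\to\mathbb G_a$ be a non-trivial homomorphism. The polynomial $\chi(f(x))$ has some degree $j\ge1$, and we may assume its leading coefficient is positive. Then $\chi$ vanishes on $\fg^{j+1}$. If $g=f(x_1)\cdots f(x_l)$ with $l\le k$ and $x_i\ge0$, we get
$$\sum_i\chi(f(x_i))=\chi(g)\ll(1+N(g))^j,$$
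whence $x_i\ll_k1+N(g)\ll N(g)$.
\end{proof}

For $f(x)=x^n$ on $\N$, we have $\Gamma(f)=\Z$ and $\cC=[0,\infty)$, and we recover Hilbert's theorem. In general $\Gamma(f)$ is Zariski dense, so it has finite index in every lattice containing it. Thus (i) provides the cone and the finite index subgroup sought in \cite{Hu}, in every torsion-free finitely generated nilpotent group. The dependence of $k$ on $\Omega$ cannot be avoided: a sum of $k$ values of $(x,x^2)$ equal to $(a,b)$ has $a^2\le kb$. Finally, a generating set $f_1,\ldots,f_r$ in the sense of \cite{LN}, with $f_i(0)=1$, is covered by taking $f(x)=f_1(x_1)\cdots f_r(x_r)$.

\end{document}
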